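\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coroll}[thm]{Corollary}
\newtheorem*{thm*}{Main Theorem}
\newtheorem*{app*}{Theorem}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

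\begin{document}
\title{\textbf{A Reid--Tai criterion for reductive groups and the singularities of moduli of $G$-bundles}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the Reid--Tai criterion from finite groups to arbitrary complex reductive groups. We prove that every divisor computing the minimal log discrepancy of a $\Q$-Gorenstein reductive quotient singularity is a monomial valuation attached to an element of finite order. For small representations we give an age formula for its log discrepancy. As an application, we compute the minimal log discrepancy at every point of the moduli spaces of semistable $G$-bundles, meromorphic $G$-Higgs bundles and meromorphic connections on a curve. This is done for all semisimple $G$, outside of one degenerate case involving factors of type $A_1$. The answer is a closed formula in the automorphism group of the point, viewed as a subgroup of $G$. It follows that these spaces have Gorenstein terminal singularities, and that their smooth points are exactly the objects whose automorphisms are central.
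\end{abstract}

\section{Introduction}
Let $G$ be a complex semisimple group and let $C$ be a smooth projective curve. Many stacks of semistable $G$-bundles with decorations on $C$ are smooth, and so the singularities of their moduli spaces are caused by automorphisms alone. Fernandez Herrero \cite[Thm.~3.1]{FH} showed that the automorphism group of such an object embeds into $G$ by restriction to a fiber. He deduced that the stack of semistable meromorphic $G$-Higgs bundles is smooth. By a general theorem on reductive quotients \cite{BGLM}, its moduli space is then klt.

One would like to know how the automorphism group determines the singularity. The basic numerical measure of a klt singularity is its minimal log discrepancy, which detects in particular whether it is canonical or terminal. For a finite automorphism group it is computed by the criterion of Reid and Tai \cite{Reid, Tai}, in terms of the ages of the group elements. Ito and Reid \cite{IR} identified the crepant divisors with monomial valuations attached to those elements. For groups of positive dimension, the available method has been to construct a desingularization by hand. Kiem and Li \cite{KiemLi} carried this out for vector bundles of rank $2$.

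In this paper we prove a version of the Reid--Tai and Ito--Reid theorems for all reductive groups. Let $V$ be a representation of a reductive group $H$, and set $X = V\git H$, with vertex $o$. An element $\gamma \in H$ of finite order has eigenvalues $e^{2\pi i w_j}$ on $V$, with $w_j \in (0,1]$. The monomial valuation with weights $w_j$ restricts to a valuation $\nu_\gamma$ on $X$. We write $A_X$ for the log discrepancy. We may assume that $V \to X$ contracts no divisor, because every reductive quotient singularity has such a presentation (Lemma \ref{lemma: presentation}).

\begin{thm*}[= Theorem \ref{thm: main}]
Suppose that $X$ is $\Q$-Gorenstein and that $V \to X$ contracts no divisor. Then $\mld_o(X) = \min_\gamma A_X(\nu_\gamma)$, and the divisors computing $\mld_o(X)$ are exactly the $\nu_\gamma$ that attain the minimum. If $V$ is small, then
\[ A_X(\nu_\gamma) = \sum_j w_j - \sum_a u_a + \delta(\gamma), \]
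where the $e^{2\pi i u_a}$, with $u_a \in [0,1)$, are the eigenvalues of $\gamma$ on the Lie algebra of $H$.
\end{thm*}

Smallness (Definition \ref{defn: small}) generalizes the absence of reflections. The term $\delta(\gamma)$ is a nonnegative integer defined by linear algebra (Definition \ref{defn: age}). It vanishes for finite groups, but it cannot be omitted in general. The proof lifts the arc through the generic point of a divisor to an equivariant arc in $V$, and then compares orders of vanishing of differential forms.

For moduli of $G$-bundles we show that $\delta$ vanishes on the elements that matter, by using the cyclic element of an affine Kac--Moody algebra. Let $M$ be a moduli space of semistable $G$-bundles, or of semistable Higgs bundles or connections with poles bounded by a divisor $D>0$. Its dimension is $c \dim G$, where $c = g-1$ in the first case and $c = 2g-2+\deg D$ in the other two. We assume that $c \geq 1$, and that $c \geq 2$ if $G$ has a factor of type $A_1$.

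\begin{app*}[= Theorem \ref{thm: moduli}]
Let $p \in M$, and let $H \subset G$ be the automorphism group of the corresponding polystable object. Then
\[ \mld_p(M) = \min_{\gamma} \left( \frac{c}{2}\big(\dim G + \dim Z_G(\gamma)\big) + \dim Z_H(\gamma) \right), \]
where $\gamma$ runs over the elements of finite order of $H$. The space $M$ has Gorenstein terminal singularities, and it is smooth at $p$ if and only if $H$ is the center of $G$.
\end{app*}

For $G$-bundles without decoration, the Gorenstein property goes back to \cite{KN} for simply connected $G$, and the smooth locus was determined in \cite{BH}. The discrepancies for $\SL_2$-bundles are those of \cite{KiemLi}.

Let us mention some related work. Equivariant arcs are the main tool in the proof of the McKay correspondence by Denef and Loeser \cite{DL}. For reductive groups, Satriano and Usatine \cite{SU} express stringy invariants as motivic integrals over the stack, and Groechenig, Wyss and Ziegler \cite{GWZ} express $p$-adic volumes as limits of generating series of twisted points. The lifting of arcs that we use is essentially the root stack valuative criterion of Bejleri, Inchiostro and Satriano \cite{BIS}. General semicontinuity and boundedness results for minimal log discrepancies were obtained recently by Landi \cite{Landi}; our concern is their exact value.

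Our method needs the stack to be smooth. It does not cover Higgs bundles without poles. It also does not prove the ascending chain condition for minimal log discrepancies of reductive quotient singularities of fixed dimension.

\section{Notation and setup}
We work over $\C$, and reductive groups may be disconnected. Let $X$ be a normal $\Q$-Gorenstein variety. For a prime divisor $F$ on a smooth birational model $Y \to X$ and a rational number $q>0$, we set
\[ A_X(q \ord_F) = q\,(1+\ord_F K_{Y/X}). \]
For a scheme point $\xi \in X$, the minimal log discrepancy $\mld_\xi(X)$ is the infimum of $A_X(\ord_F)$ over the $F$ with center $\overline{\{\xi\}}$. We say that $F$ computes it if $F$ attains the infimum. These numbers are invariant under \'etale morphisms. If $Z$ is a subvariety with generic point $\xi$, then a general closed point $p \in Z$ satisfies \cite{Ambro}
\begin{equation} \label{eqn: general point}
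\mld_p(X) = \mld_\xi(X) + \dim Z.
\end{equation}

Let $H$ be a reductive group with Lie algebra $\h$, and let $V$ be a representation of $H$. We denote by $\pi: V \to X = V \git H$ the quotient. We set $o = \pi(0)$ and $n = \dim X$, and we assume that $n \geq 1$. These are the local models for good moduli spaces of smooth stacks with affine diagonal: one takes $H$ to be the automorphism group of a closed point and $V$ to be its tangent space \cite{AHR}. A prime divisor of $V$ is called contracted if its image has codimension at least $2$ in $X$.

\begin{lemma} \label{lemma: presentation}
The germ $(X,o)$ is \'etale locally isomorphic to the vertex of a quotient $V' \git H'$ such that $V'$ has no contracted divisors.
\end{lemma}
\begin{proof}
The contracted divisors lie in the locus where the fiber dimension of $\pi$ jumps, so there are finitely many. Their complement $W$ is a smooth affine $H$-variety. Choose a nonzero $f \in \C[X]$ that vanishes on their images. Then $\C[W]^H \subset \C[X][f^{-1}]$. Since $\pi$ is surjective, every prime divisor of $X$ is dominated by a prime divisor of $W$. Hence the elements of $\C[W]^H$ have no poles on $X$, and $W \git H = X$ by normality.

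Let $(H',V')$ be the Luna slice \cite{Luna1} at the closed orbit of $W$ over $o$. It has no contracted divisor through the origin. The contracted divisors of $V'$ are stable under scaling, so there are none.
\end{proof}

\begin{defn} \label{defn: small}
Let $V^\circ \subset V$ be the set of points whose orbit is closed and whose stabilizer is the kernel of $H \to \GL(V)$. We say that $V$ is small if this kernel is finite, $\det V$ is trivial on $H^0$, and $V \setminus V^\circ$ has codimension at least $2$.
\end{defn}

Fix $\gamma \in H$ with $\gamma^m=1$. Choose linear coordinates $x_1, \ldots, x_N$ on $V$ such that $x_j(\gamma v) = e^{2 \pi i w_j} x_j(v)$ with $w_j \in (0,1]$. We give weight $w_j$ to both $x_j$ and $dx_j$. For a polynomial, or for a polynomial section of $(\Omega^n_V)^{\otimes r}$, we denote by $\wt_\gamma$ the smallest weight of its monomials.

Let $\nu_\gamma$ be the restriction of the valuation $\wt_\gamma$ to $\C(X)$. Every monomial of an invariant polynomial is fixed by $\gamma$, so $\nu_\gamma$ takes integer values. Its center is $o$. It is the nontrivial restriction of a divisorial valuation, so its residue field has transcendence degree $n-1$. By \cite[Lemma 2.45]{KM}, we have $\nu_\gamma = q \ord_F$ for a divisor $F$ with center $o$ and an integer $q \geq 1$.

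For a representation $U$ of $H$ and $w \in \frac{1}{m}\Z$, let $U_w$ be the $e^{2\pi i w}$-eigenspace of $\gamma$. We denote by $LU$ the space of Laurent series $\sum_w y_w t^w$ with $y_w \in U_w$. Equivalently, if $\tau = t^{1/m}$ and $\zeta = e^{2\pi i/m}$, it consists of the $y \in U(\!(\tau)\!)$ with $y(\zeta\tau) = \gamma y(\tau)$. The series with exponents $w \geq 0$, respectively $w>0$, form free $\C[\![t]\!]$-modules $L_{\geq 0}U$ and $L_{>0}U$ of rank $\dim U$. We always normalize orders of vanishing by $\ord(t)=1$. For every $f \in \C[V]$ we have
\begin{equation} \label{eqn: weight as order}
\wt_\gamma(f) = \min_{v \in L_{>0}V} \ord f(v).
\end{equation}

\begin{defn} \label{defn: age}
Let $e^{2\pi i u_a}$, with $u_a \in [0,1)$, be the eigenvalues of $\gamma$ on $\h$. We set
\[ \delta(\gamma) = \min_{v \in L_{>0}V} \dim_{\C} \frac{\{\eta \in L\h \, : \, \eta \cdot v \in L_{>0}V\}}{L_{\geq 0}\h}, \qquad \age(\gamma) = \sum_j w_j - \sum_a u_a + \delta(\gamma). \]
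\end{defn}

By the theory of elementary divisors, the dimension in this definition is the order of the ideal of maximal minors of the $\C[\![t]\!]$-linear map
\begin{equation} \label{eqn: action map}
L_{\geq 0}\h \to L_{>0}V, \qquad \eta \mapsto \eta \cdot v.
\end{equation}
In particular it is zero if and only if \eqref{eqn: action map} is injective modulo $t$. This is a Zariski open condition on the class of $v$ modulo $t$.

\section{The main theorem}
We keep the notation of the previous section. Throughout, $\gamma$ runs over the elements of finite order of $H$.

\begin{thm} \label{thm: main}
Suppose that $X = V\git H$ is $\Q$-Gorenstein and that $V$ has no contracted divisors.
\begin{enumerate}[(1)]
\item We have $\mld_o(X) = \min_\gamma A_X(\nu_\gamma)$.
\item The valuations $\ord_F$ that compute $\mld_o(X)$ are exactly the $\nu_\gamma$ that attain this minimum.
\item Every small representation satisfies the hypotheses above, and in that case $A_X(\nu_\gamma) = \age(\gamma)$ for all $\gamma$.
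\end{enumerate}
\end{thm}

We need two lemmas. The first one lifts arcs. Except for the vanishing of $v(0)$, it is a case of the valuative criterion in \cite{BIS}. We include a proof for completeness.

\begin{lemma} \label{lemma: lifting}
Let $K \supset \C$ be an algebraically closed field, and let $f \in X(K[\![t]\!])$ satisfy $f(0)=o$. Then there are $m \geq 1$, an element $\gamma \in H(\C)$ with $\gamma^m=1$, and an arc $v \in V(K[\![\tau]\!])$, where $\tau^m=t$, such that
\[ \pi(v) = f, \qquad v(\zeta \tau) = \gamma v(\tau), \qquad v(0)=0. \]
\end{lemma}
\begin{proof}
Embed $H \subset \GL_k$ and set $W = \GL_k \times^H V$. This is an affine variety with $W \git \GL_k = X$. We embed it equivariantly as a closed subvariety of a sum $U$ of mixed tensor powers of the standard representation.

The fiber of $W$ over $f \in X(K(\!(t)\!))$ contains a unique closed geometric orbit, which is therefore defined over $K(\!(t)\!)$. Over a perfect field of dimension at most $1$, every homogeneous space under a connected linear group has a rational point \cite[III.2.4]{Serre}. So this orbit contains a point $y \in W(K(\!(t)\!))$. The closure of the orbit in $W_{K[\![t]\!]}$ is closed and invariant, and so its image in $X_{K[\![t]\!]}$ is closed. It follows that the closure is faithfully flat over $K[\![t]\!]$. Hence $y$ has an integral translate over some finite extension $K'$ of $K(\!(t)\!)$.

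Consider the Bruhat--Tits building of split norms on $(K')^k$. Every such norm induces a norm on $U \otimes K'$. Let $\Omega$ be the set of norms for which $y$ has norm at most $1$. The apartment given by a basis $b \in \GL_k(K')$ is a copy of $\mathbb{R}^k$. In it, $\Omega$ is cut out by the inequalities
\begin{equation} \label{eqn: polyhedron}
\ord\,(b^{-1}y)_\chi + \langle \chi, a \rangle \geq 0 \qquad (a \in \mathbb{R}^k),
\end{equation}
where $\chi$ runs over the weights of $U$. Thus $\Omega$ is closed and convex. It is Galois stable, and we have seen that it is nonempty. By the Bruhat--Tits fixed point theorem it contains a Galois invariant norm. By tame descent \cite{Prasad}, this norm is split by a basis $b$ defined over $K(\!(t)\!)$.

For this basis the rational inequalities \eqref{eqn: polyhedron} have a real solution, hence a rational solution $\mu/m$ with $\mu \in \Z^k$. We view $\mu$ as a cocharacter and set $\tau = t^{1/m}$. Then $y' = \mu(\tau)b^{-1}y$ lies in $W(K[\![\tau]\!])$ and satisfies $y'(\zeta\tau) = \mu(\zeta)y'(\tau)$.

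Choose $u_0 \in \GL_k(K)$ that lifts the image of $y'(0)$ in $\GL_k/H$, and set $\gamma = u_0^{-1}\mu(\zeta)u_0 \in H(K)$. Let $\Z/m$ act on $\GL_k$ by $u \mapsto \mu(\zeta) u \gamma^{-1}$. The morphism $\GL_k \to \GL_k/H$ is smooth and equivariant, and $u_0$ is a fixed point. So the image of $y'$ lifts to an equivariant arc $u$ through $u_0$. The arc $v = u^{-1}y'$ lies in $V(K[\![\tau]\!])$ and satisfies the first two conditions.

We now arrange that $v(0)=0$. The point $v(0) \in V^\gamma(K)$ maps to $o$. The morphism $V^\gamma \git Z_H(\gamma) \to X$ is finite \cite{Luna2} and commutes with scaling, so $v(0)$ lies in the null cone of $Z_H(\gamma)$. By the Hilbert--Mumford criterion, there is a cocharacter $\lambda$ that commutes with $\gamma$ and contracts $v(0)$ to $0$. Choose an integer $e$ larger than the absolute values of all the weights of $\lambda$ on $V$. Then $v_1(\tau_1) = \lambda(\tau_1) v(\tau_1^e)$ satisfies all three conditions, for the integer $me$ and the element $\lambda(e^{2\pi i/me})\gamma$.

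Finally, the elements of a given finite order form finitely many conjugacy classes, all defined over $\C$. After translating the arc by an element of $H(K)$, we may assume that $\gamma \in H(\C)$.
\end{proof}

The second lemma reads off log discrepancies from differential forms, in the spirit of \cite{Temkin}. Let $K$ be a field of finite transcendence degree over $\C$. The continuous differentials of $K(\!(\tau)\!)$ over $\C$ contain the lattice
\[ \Lambda = \big(\Omega^1_{K/\C} \otimes_K K[\![\tau]\!]\big) \oplus K[\![\tau]\!] \, d\log \tau. \]
We use $\Lambda$ to extend $\ord$ to differential forms and their tensor powers. Note that $\ord(df) \geq \ord(f)$ for all $f \in K(\!(\tau)\!)$.

\begin{lemma} \label{lemma: forms}
Let $\varphi: \C(X) \to K(\!(\tau)\!)$ be an embedding over $\C$ such that $\nu = \ord \circ \varphi$ is a divisorial valuation with center on $X$. If $\sigma$ generates $\mathcal{O}_X(rK_X)$, then $\ord(\varphi^*\sigma) = r A_X(\nu)$.
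\end{lemma}
\begin{proof}
Write $\nu = q\ord_F$. Let $y_1$ be a local equation of $F$, and let $y_2, \ldots, y_n$ be units along $F$ whose residues form a transcendence basis of $\C(F)$. Up to a unit along $F$, we have
\[ \sigma = y_1^{\,rA_X(\ord_F)} \, (d\log y_1 \wedge \cdots \wedge d \log y_n)^{\otimes r}. \]
The forms $d\log \varphi(y_i)$ lie in $\Lambda$. For $i \geq 2$, their reductions modulo $\tau$ lie in $\Omega^1_{K/\C}$, and they are linearly independent because the characteristic is $0$. The reduction of $d \log \varphi(y_1)$ has a nonzero component along $d\log\tau$. Therefore the wedge product has order $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Since $X$ is a normal cone, its Picard group is trivial. Choose $r \geq 1$ and a generator $\sigma$ of $\mathcal{O}_X(rK_X)$. No divisor of $V$ maps into the singular locus of $X$, so $\pi^*\sigma$ extends to a polynomial section of $(\Omega_V^n)^{\otimes r}$.

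We first claim that
\begin{equation} \label{eqn: discrepancy is weight}
rA_X(\nu_\gamma) = \wt_\gamma(\pi^*\sigma).
\end{equation}
Take $K = \C(c_1, \ldots, c_N)$ with independent variables $c_j$, and substitute $x_j = c_j t^{w_j}$. Then $dx_j$ becomes $c_jt^{w_j}(d\log c_j + w_j \, d\log t)$, and the forms in parentheses are part of a basis of $\Lambda$. So this substitution turns $\wt_\gamma$ into $\ord$, both for functions and for forms. The claim now follows from Lemma \ref{lemma: forms}. In particular $A_X(\nu_\gamma)$ lies in $\frac{1}{r}\Z_{>0}$. Since $\nu_\gamma$ is a positive integer multiple of some $\ord_F$ with center $o$, we get
\begin{equation} \label{eqn: easy inequality}
A_X(\nu_\gamma) \geq \mld_o(X).
\end{equation}
Equality forces this multiple to be $1$.

\medskip
\noindent (1) Let $F$ be a divisor with center $o$, and let $K$ be an algebraic closure of $\C(F)$. The completed local ring at the generic point of $F$ is isomorphic to $\C(F)[\![t]\!]$ as a $\C$-algebra. This gives an arc $f \in X(K[\![t]\!])$ that induces the valuation $\ord_F$. Let $(\gamma, v)$ be a lift as in Lemma \ref{lemma: lifting}. The exponents of $t$ in $x_j(v)$ are positive and congruent to $w_j$ modulo $1$, so
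\[ x_j(v) = b_j t^{w_j} + (\text{terms of higher order}), \qquad b_j \in K. \]
Hence $x_j(v)$ and its differential have order at least $w_j$. By Lemma \ref{lemma: forms} and \eqref{eqn: discrepancy is weight},
\begin{equation} \label{eqn: hard inequality}
rA_X(\ord_F) = \ord(v^*\pi^*\sigma) \geq \wt_\gamma(\pi^*\sigma) = rA_X(\nu_\gamma).
\end{equation}
Together with \eqref{eqn: easy inequality}, this proves (1).

\medskip
\noindent (2) The equality case of \eqref{eqn: easy inequality} shows that every minimizing $\nu_\gamma$ computes $\mld_o(X)$. Conversely, suppose that $F$ computes $\mld_o(X)$, so that equality holds in \eqref{eqn: hard inequality}. We shall show that $\ord_F = \nu_\gamma$.

Let $\alpha$ be the part of lowest weight of $\pi^*\sigma$, and let $v_0$ be the arc with coordinates $b_jt^{w_j}$. Equality in \eqref{eqn: hard inequality} means that $v_0^*\alpha \neq 0$. Let $Z \subset V$ be the smallest subvariety defined over $\C$ that contains $v_0$. Then $\alpha$ restricts to a nonzero form on $Z$, so there is a smooth point $z \in Z$ with $\alpha|_{T_zZ} \neq 0$.

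Let $h \in \C[X]$ be nonzero, and let $h_0 \in \C[V]$ be its part of lowest weight. It suffices to show that $h_0$ does not vanish on $Z$. Indeed, in that case $h_0(v_0) \neq 0$, and so $\ord_F(h) = \ord h(v) = \wt_\gamma(h)$.

At a general point of $V$, the value of $\pi^*\sigma$ is $\beta^{\otimes r}$ for a decomposable $n$-form $\beta$ with $dh \wedge \beta = 0$. This is a closed condition on the pair $(\pi^*\sigma, dh)$, and it is invariant under rescaling either entry. So it holds at every point. The pair $(\alpha, h_0)$ is a limit of rescaled pullbacks of $(\pi^*\sigma, h)$ under the dilations $x_j \mapsto s^{mw_j}x_j$. Hence the same condition holds for $(\alpha, dh_0)$.

In an analytic neighborhood of $z$ we can therefore write $\alpha = \beta^{\otimes r}$, where $\beta$ is holomorphic, decomposable and nowhere zero, and $dh_0 \wedge \beta = 0$. The kernel of $\beta$ is a subbundle $\mathcal{D} \subset T_V$ of corank $n$ on which $dh_0$ vanishes. Since $\beta|_{T_zZ} \neq 0$, we have $\mathcal{D}_z + T_zZ = T_zV$. So the flows of a local frame of $\mathcal{D}$, applied successively to the points of $Z$, fill a neighborhood of $z$. The function $h_0$ is constant along these flows. If it vanished on $Z$, then it would vanish identically, which is a contradiction.

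\medskip
\noindent (3) Suppose that $V$ is small. By Luna's slice theorem, $V^\circ$ is open and is a principal bundle, for the image of $H$ in $\GL(V)$, over a smooth open subset $X^\circ \subset X$. Every prime divisor of $V$ meets $V^\circ$, so none is contracted. Every prime divisor of $X$ is dominated by one of $V$, so $X \setminus X^\circ$ has codimension at least $2$.

Let $\xi_1, \ldots, \xi_d$ be a basis of $\h$ with $\xi_a \in \h_{u_a}$. As in \cite{Knop}, we contract $dx_1 \wedge \cdots \wedge dx_N$ with the vector fields $\xi_a$. This gives the $n$-form
\[ \theta = \sum_{|J| = d} \pm M_J \, dx_{J^c}, \qquad M_J(v) = \det\big(x_j(\xi_a v)\big)_{j \in J, \, 1 \leq a \leq d}. \]
It is horizontal, and it has no zeros on $V^\circ$. The group $H$ acts on it by a character that is trivial on $H^0$, say of order $r$. So $\theta^{\otimes r}$ descends to a generator $\sigma$ of $\mathcal{O}_X(rK_X)$. In particular $X$ is $\Q$-Gorenstein, and $K_X$ is Cartier if $\det V \cong \det \h$. By \eqref{eqn: discrepancy is weight},
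\[ A_X(\nu_\gamma) = \min_J \Big( \wt_\gamma(M_J) + \sum_{j \notin J} w_j \Big). \]
On the other hand, consider the bases $t^{u_a}\xi_a$ of $L_{\geq 0}\h$ and $t^{w_j}\partial/\partial x_j$ of $L_{>0}V$. In these bases the maximal minors of \eqref{eqn: action map} are $t^{\sum_a u_a - \sum_{j \in J}w_j}M_J(v)$. Using \eqref{eqn: weight as order}, we obtain
\[ \delta(\gamma) = \min_J \Big( \wt_\gamma(M_J) + \sum_a u_a - \sum_{j \in J}w_j \Big). \]
Subtracting the two formulas gives $A_X(\nu_\gamma) = \age(\gamma)$.
\end{proof}

The theorem yields the following criterion.

\begin{coroll} \label{coroll: reid tai}
Let $\mathcal{M}$ be a smooth stack of finite type with affine diagonal and with a good moduli space $M$. For $p \in M$, let $H_p$ and $V_p$ be the automorphism group and the tangent space of the closed point of $\mathcal{M}$ over $p$. Suppose that every $V_p$ is small. Then $M$ is canonical (respectively terminal) if and only if
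\[ \age(\gamma) - \dim V_p^{H_p} \geq 1 \quad (\text{respectively} > 1) \]
for all $p$ such that $H_p$ acts nontrivially on $V_p$, and all $\gamma \in H_p$ of finite order.
\end{coroll}
\begin{proof}
\'Etale locally at $p$, the space $M$ is a product $V_p^{H_p} \times X'$, where $X'$ is a cone with vertex $o'$. If $H_p$ acts nontrivially, then $S = V_p^{H_p} \times \{o'\}$ lies outside of $X^\circ$, so it has codimension at least $2$. By \eqref{eqn: general point}, the minimal log discrepancy at the generic point of $S$ is $\mld_p(M) - \dim V_p^{H_p}$. So the condition is necessary by Theorem \ref{thm: main}.

Conversely, let $F$ be an exceptional divisor with center $Z$, and let $p \in Z$ be general. If $H_p$ acts trivially, then $M$ is smooth at $p$, and so $A_M(\ord_F) \geq 2$. Suppose that it acts nontrivially. The dimension and the number of components of the automorphism group are constant on $Z$ near $p$. The stabilizers in the local model are subgroups of $H_p$, so this forces $Z \subset S$. By \eqref{eqn: general point}, we get $A_M(\ord_F) \geq \mld_p(M) - \dim V_p^{H_p}$.
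\end{proof}

\section{Examples}
\begin{example}[Finite groups]
If $H \subset \GL(V)$ is finite, then $V$ is small exactly when $H$ contains no reflections, and $\age(\gamma) = \sum_j w_j$. This is the usual age plus $\dim V^\gamma$; the extra term appears because our valuations are centered at the vertex. We recover the Reid--Tai criterion.
\end{example}

\begin{example}[Tori]
Suppose that $H$ is a torus and that $V$ is small. All the $u_a$ vanish. The reduction of \eqref{eqn: action map} modulo $t$ is the infinitesimal action at a point of $V$, which is injective at a general point. So $\delta=0$ and $\mld_o(X) = \min_\gamma \sum_j w_j$. This is the familiar minimum over the interior lattice points of the cone of the toric variety $X$.
\end{example}

\begin{example}[The term $\delta$ is necessary]
Let $H = \SL_2$ and $V = (\C^2)^{\oplus k}$ with $k \geq 3$. This representation is small, and $X$ is the affine cone over the Grassmannian of planes in $\C^k$. The elements $1$ and $-1$ have ages $2k$ and $k$.

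Every other $\gamma$ has eigenvalues $e^{\pm 2\pi i s}$ with $0<s<1/2$. For such an element $\sum w_j - \sum u_a = k-1$. The $k$ components of a general $v$ generate the lattice $L_{>0}\C^2$. So $\eta \cdot v$ lies in $L_{>0}V$ if and only if $\eta$ preserves this lattice. These $\eta$ form a maximal parahoric subalgebra, in which the Iwahori subalgebra $L_{\geq 0}\h$ has codimension $1$. Thus $\delta(\gamma)=1$ and $\mld_o(X) = k$. For $k=3$ we have $X = \mathbb{A}^3$, and omitting $\delta$ would give the wrong value $2$.
\end{example}

\section{Applications to moduli over a curve}
Let $G$ be a connected semisimple group with Lie algebra $\g$, and let $C$ be a smooth connected projective curve of genus $g$. We fix a topological type of $G$-bundles, and we let $\mathcal{M}$ be one of the following stacks.
\begin{enumerate}[(A)]
\item The stack of semistable $G$-bundles. In this case we set $c = g-1$.
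\item The stack of semistable $G$-Higgs bundles, or of semistable $G$-bundles with connection, with poles bounded by a fixed nonzero effective divisor $D$. In this case we set $c = 2g-2+\deg D$.
\end{enumerate}
These stacks are smooth and admit quasiprojective good moduli spaces $M$; see \cite{Ramanathan}, \cite[Prop.~5.5]{FH} and \cite{FHZ}. We assume throughout this section that
\begin{equation} \label{eqn: assumption}
c \geq 2, \quad \text{or} \quad c = 1 \text{ and $G$ has no factor of type } A_1.
\end{equation}
In case (A) with $g \geq 2$, this only excludes factors of type $A_1$ in genus $2$.

Fix $p \in M$. Let $H$ be the automorphism group of the closed point of $\mathcal{M}$ over $p$, and let $E$ be the underlying $G$-bundle. By \cite[Thm.~3.1]{FH}, restriction to any fiber of $E$ is a closed immersion on $H$. In this way we view $H$ as a reductive subgroup of $G$ that contains the center $Z(G)$.

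\begin{thm} \label{thm: moduli}
With notation and assumptions as above, the following hold.
\begin{enumerate}[(1)]
\item We have $\mld_p(M) = \min_\gamma a(\gamma)$, where $\gamma \in H$ has finite order and
\[ a(\gamma) = \frac{c}{2}\big(\dim \g + \dim \g^\gamma\big) + \dim \h^\gamma. \]
\item The space $M$ has Gorenstein terminal singularities.
\item The point $p$ is smooth if and only if $H = Z(G)$.
\end{enumerate}
\end{thm}

We will use the following count of roots. Let $S \subset G$ be a nontrivial torus, and choose a system of positive roots for which a general cocharacter of $S$ is dominant. At least $\dim S$ simple roots are nontrivial on $S$. If there is no factor of type $A_1$, then the highest root of some simple factor is a further positive root that is nontrivial on $S$. So \eqref{eqn: assumption} implies
\begin{equation} \label{eqn: root count}
\frac{c}{2}\big(\dim \g - \dim \g^S\big) > \dim S.
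\end{equation}

\begin{lemma} \label{lemma: tangent}
The tangent space $V$ at the closed point over $p$ is isomorphic to $\h \oplus \g^{\oplus c}$ as a representation of $H$. This representation is small.
\end{lemma}
\begin{proof}
Write $\Ad(E) = \bigoplus_\rho \rho \otimes W_\rho$, where $\rho$ runs over the irreducible representations of $H$. The rank of $W_\rho$ is the multiplicity of $\rho$ in $\g$.

In case (A) we have $\h = H^0(\Ad(E))$ and $V = H^1(\Ad(E))$. The bundle $\Ad(E)$ is semistable of degree $0$ \cite[Thm.~3.18]{RR}. So its summands $W_\rho$ have degree $0$, and $\chi(W_\rho) = -c \operatorname{rk} W_\rho$.

In case (B), $\h$ and $V$ are the hypercohomology groups $\mathbb{H}^0$ and $\mathbb{H}^1$ of the complex $\Ad(E) \to \Ad(E) \otimes \Omega^1_C(D)$. The group $\mathbb{H}^2$ is dual to the space of elements of $\h$ that vanish along $D$, which is zero by \cite[Thm.~3.1]{FH}. The multiplicity of $\rho$ in the Euler characteristic is $\chi(W_\rho) - \chi(W_\rho \otimes \Omega^1_C(D)) = -c\operatorname{rk}W_\rho$.

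In both cases we obtain $V \cong \h \oplus \g^{\oplus c}$. The kernel of the action is $Z(G)$, and $\det V \cong \det \h$ is trivial on $H^0$.

By the Hilbert--Mumford criterion, the points of $V$ that are not stable lie in finitely many sets $H \cdot V^{\lambda \geq 0}$, where $\lambda$ is a nontrivial cocharacter. Such a set has codimension at least
\[ \dim V^{\lambda<0} - \dim \h^{\lambda<0} = c \dim \g^{\lambda <0}. \]
This is at least $2$, by \eqref{eqn: root count} applied to the image of $\lambda$. At a stable point, the slice representation of the finite stabilizer is $\g^{\oplus c}$. It has trivial determinant, so it contains no reflections. By the slice theorem, the stable points whose stabilizer is larger than $Z(G)$ also form a set of codimension at least $2$.
\end{proof}

The key step is the following vanishing. It is an infinitesimal relative of the fact that the affine Springer fiber of a general topologically nilpotent element has dimension $0$ \cite{KL}.

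\begin{lemma} \label{lemma: delta vanishes}
Let $V = \h \oplus \g^{\oplus c}$, and let $\gamma \in H$ have finite order. If $\h^\gamma$ is abelian, then $\delta(\gamma)=0$.
\end{lemma}
\begin{proof}
Write $\h = \z \oplus \s$, where $\z$ is the center and $\s$ is semisimple. Since $\h \subset \g$, the representation $V$ has a direct summand $\s \oplus \s$. We shall show that each of the following two open conditions on $v \in L_{>0}V$ is satisfied by some $v$.
\begin{enumerate}[(i)]
\item Let $v_1, v_2 \in L_{>0}\s$ be the components of $v$ in $\s \oplus \s$. If $\eta \in L\s$ satisfies $[\eta, v_1], [\eta,v_2] \in L_{>0}\s$, then $\eta \in L_{\geq 0}\s$.
\item If $\eta \in L\z$ satisfies $\eta \cdot v \in L_{>0}V$, then $\eta \in L_{\geq 0}\z$.
\end{enumerate}
A general $v$ then satisfies both, and the lemma follows. Indeed, suppose that $\eta \in L\h$ and $\eta \cdot v \in L_{>0}V$. The component of $\eta$ in $L\s$ lies in $L_{\geq 0}\s$ by (i). After subtracting it, we can apply (ii).

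For (i), we may treat each $\gamma$-orbit of simple factors of $\s$ separately. If an orbit has $k$ elements, then projection to one factor identifies its loop algebra with the loop algebra of that factor for $\gamma^k$, up to rescaling the degrees. So we may assume that $\s$ is simple.

By \cite[Thm.~8.5]{Kac}, the Laurent polynomials in $L\s$ form a possibly twisted affine Kac--Moody algebra, without its center and derivation. The Chevalley generators $e_0, \ldots, e_l$ are homogeneous of nonnegative degree in $t$. These degrees are positive, because $\s^\gamma$ is abelian. Hence the negative, zero and positive parts for the grading by $t$ coincide with those for the principal grading, in which every $e_i$ has degree $1$.

Take $v_1 = \sum e_i$ and $v_2 = \sum c_ie_i$ with general $c_i \in \C$. To check (i), we may assume that $\eta$ lies in the negative part. Its brackets with $v_1$ and $v_2$ have principal degrees at most $0$. So if they lie in $L_{>0}\s$, then they vanish. In the principal realization of the loop algebra, we have $e_i = E_i \otimes z$ for elements $E_i$ that generate $\s$. Each homogeneous component of $\eta$ has the form $y \otimes z^{-k}$, where $y \in \s$ commutes with both $\sum E_i$ and $\sum c_iE_i$.

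The centralizer of the cyclic element $\sum E_i$ is a Cartan subalgebra $\mathfrak{t} \subset \s$ \cite[Prop.~14.3]{Kac}. So $y \in \mathfrak{t}$, and $y$ is killed by every root of $\mathfrak{t}$ that occurs in $\sum c_iE_i$. For general $c_i$, these are all the roots that occur in some $E_i$. Therefore $y$ commutes with every $E_i$, and so $y=0$. This proves (i).

For (ii), let $\chi$ be a weight of $\z$ on $V$, and let $k$ be the size of its $\gamma$-orbit. Choose an eigenvector $y$ of $\gamma^k$ in the weight space of $\chi$. Its eigenvalue is $e^{2\pi i kw}$ for some $w \in (0,1/k]$. The element
\[ t^w \sum_{j=0}^{k-1} e^{-2\pi i jw}\gamma^j y \]
lies in $L_{>0}V$, and its $\chi$-component is $t^wy$. So for general $v$, the $\chi$-component of $v$ has order at most $1/k$.

Since $\chi$ is fixed by $\gamma^k$, the series $\chi(\eta)$ has exponents in $\frac{1}{k}\Z$ for every $\eta \in L\z$. If $\eta \cdot v \in L_{>0}V$, then its order is greater than $-1/k$, and hence nonnegative. The weights $\chi$ span $\z^*$, because $H$ acts with finite kernel. This proves (ii).
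\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: moduli}]
(1) The eigenvalues of $\gamma$ on $\g$ and on $\h$ are symmetric under inversion, since $\gamma$ preserves compact real forms of both algebras. So the $w_j$ of one copy of $\g$ add up to $\frac{1}{2}(\dim \g + \dim \g^\gamma)$. The sum of the $w_j$ of the summand $\h$ exceeds $\sum u_a$ by $\dim \h^\gamma$. By Lemma \ref{lemma: tangent}, this gives $\age(\gamma) = a(\gamma) + \delta(\gamma)$.

In view of Theorem \ref{thm: main} and Lemma \ref{lemma: delta vanishes}, it suffices to show that $\h^\gamma$ is abelian whenever $\gamma$ minimizes $a$. Let $S$ be a maximal torus of $Z_H(\gamma)$, and let $s \in S$ be a general element of finite order. The fixed spaces of $\gamma s$ are $(\g^\gamma)^S$ and $(\h^\gamma)^S = \operatorname{Lie}(S)$. So $a(\gamma s) < a(\gamma)$ unless $\h^\gamma = \operatorname{Lie}(S)$, as desired.

\medskip
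\noindent (2) We have $\det V \cong \det\h$. By the proof of Theorem \ref{thm: main}(3), the divisor $K_M$ is Cartier. The space $M$ is Cohen--Macaulay by the Hochster--Roberts theorem, so it is Gorenstein.

Suppose that $H \neq Z(G)$, and set $d = \dim \g - \dim \g^H > 0$. Since $\dim V^H = \dim \h^H + c\dim \g^H$, every $\gamma$ satisfies
\[ \age(\gamma) - \dim V^H \geq \frac{cd}{2}. \]
The Killing form is nondegenerate on $\g^H$, so $\g^H$ acts on its orthogonal complement through $\mathfrak{so}_d$. The kernel of this action is an ideal of $\g$. The quotient of $\g$ by this ideal is a nonzero semisimple algebra of dimension at most $d(d+1)/2$. Therefore $d \geq 2$, and $d \geq 3$ if there is no factor of type $A_1$. By \eqref{eqn: assumption} we get $cd/2>1$. Hence $M$ is terminal by Corollary \ref{coroll: reid tai}.

\medskip
\noindent (3) If $H=Z(G)$, then $H$ acts trivially on $V$, and so $p$ is smooth. Suppose that $H \neq Z(G)$. At a smooth point the minimal log discrepancy is $\dim M = c \dim \g$. So it suffices to find $\gamma$ such that
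\[ \dim M - a(\gamma) = \frac{c}{2}\big(\dim \g - \dim \g^\gamma\big) - \dim \h^\gamma \]
is positive. If $H$ is finite, then any element outside of $Z(G)$ works. Otherwise we take a general element of finite order in a maximal torus $S$ of $H$, and we apply \eqref{eqn: root count}.
\end{proof}

We end by evaluating the formula in two cases.

\begin{example}[Vector bundles]
Let $G = \SL_r$, and let $p$ be a direct sum of $k$ stable objects of ranks $r_1, \ldots, r_k$. Every semisimple automorphism is conjugate to one that acts by a scalar on each summand. The minimum of $a(\gamma)$ is attained when these scalars are distinct, and so
\[ \mld_p(M) = \frac{c}{2}\Big(r^2 + \sum_{i=1}^k r_i^2 - 2\Big) + k - 1. \]
Note that the answer does not depend on which summands are isomorphic to each other. For bundles of rank $2$ and $g \geq 3$, it equals $2g-1$ at every singular point. By \eqref{eqn: general point}, the value at the generic point of the Kummer variety is $g-1$. Both numbers agree with the discrepancies found in \cite{KiemLi}.
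\end{example}

\begin{example}[The trivial object]
Let $G$ be simple, of rank $\ell$ and Coxeter number $h$. Let $p$ be the trivial bundle, with the zero Higgs field or the trivial connection in case (B). Then $H=G$, and the minimum of $a(\gamma)$ is attained exactly at the regular elements. Since $\dim G = \ell(h+1)$, we get
\[ \mld_p(M) = \ell\Big(1 + \frac{c(h+2)}{2}\Big). \]
For $G = E_8$ this is $128c+8$, on a space of dimension $248c$.

Moreover, exactly one divisor computes $\mld_p(M)$. Indeed, in the adjoint group every regular $\gamma$ of finite order is conjugate to $\exp(2\pi i x)$, for some $x$ in the interior of the fundamental alcove. Conjugation by $t^{-x}$ identifies $L_{>0}\g$ with the pronilpotent radical of the standard Iwahori subalgebra, which does not depend on $x$. By \eqref{eqn: weight as order}, all regular elements define the same valuation $\nu_\gamma$. Uniqueness now follows from Theorem \ref{thm: main}(2).
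\end{example}

\end{document}
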